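\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\ex}{{\rm ex}}
\newcommand{\G}{{\rm G}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\ms}[1]{{\mathsf #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\mtt}[1]{{\mathtt #1}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title[Critical stationary states and the $\Phi^4$ measure]
{Critical stationary states of reaction--diffusion processes:
arbitrary reaction strength and the $\Phi^4$ limit}
\author{Claude}
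\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider symmetric exclusion on the $d$-dimensional torus of side $n$,
speeded up by $n^2$ and superposed with a nearest-neighbour Glauber dynamics
of strength $a$, near its critical point. For every $a>0$ and every $d\le3$,
we prove that the stationary magnetization divided by $n^{3d/4}$ converges to
the law with density proportional to $\exp\{-2\theta y^2-y^4\}$, and that the
remaining modes are Gaussian and independent of it. The quartic law was known
for $d=1$ and small $a$. We also let $a=a_n$ grow. In dimensions one and two,
after an explicit shift of the critical point, the limit persists as long as
$a_n=o(n^{d/2})$. When $a_n/n^{d/2}$ has a positive limit, the stationary
density field converges to the $\Phi^4_d$ measure on the torus.
\end{abstract}

\maketitle

\section{Introduction}

At a critical point, the order parameter of a particle system is expected to
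have non-Gaussian fluctuations, described by a quartic potential. This is well
understood when the interaction has long range. Dawson \cite{Daw} treated a
mean-field model. For the Ising model with Kac interaction, the Glauber
dynamics converges to the dynamical $\Phi^4_d$ model for $d\le 3$
\cite{BPRS,MW,GMW}, and the two-dimensional Gibbs measures converge to the
$\Phi^4_2$ measure \cite{HI}.

The reaction--diffusion process of De Masi, Ferrari and Lebowitz \cite{DFL}
combines fast stirring with local spin flips of strength $a$. It is not
reversible, and its stationary state is not explicit. Away from criticality
and for a weakly nonlinear reaction, Gaussian stationary fluctuations were
obtained in \cite{GJMM} by the relative entropy method of \cite{JM}. At
criticality and in dimension one, Dagallier and Landim \cite{DL} showed that
the magnetization converges to a diffusion with cubic drift. Their theorem
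holds for small $a$, and for all $a$ under a conjectured logarithmic Sobolev
inequality. Cardoso, Landim and Tsunoda \cite{CLT} then identified the
stationary fluctuations, again for $d=1$ and small $a$. They single out the
derivation of the $\Phi^4_d$ field, $d\le3$, from this model as a central open
problem.

In this paper we remove both restrictions from the theorems of \cite{CLT}, and
we solve the $\Phi^4_d$ problem for the stationary state in dimensions one and
two.

More precisely, the quartic law of the magnetization and the Gaussian law of
the other modes hold for all $a>0$ and $d\le3$. They hold in $d=4$ as well,
but with a shifted parameter. For $d\le2$ we cover every sequence $a_n$ from
constants up to order $n^{d/2}$. Below that order the limiting field is
constant in space, and at that order it is the $\Phi^4_d$ field. In $d=2$ this
requires a logarithmically divergent counterterm, which we compute. We know of
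no earlier derivation of a $\Phi^4$ measure from this model. We do not obtain
$\Phi^4_3$: it should appear at $a_n\asymp n^{3/2}$, whereas in $d=3$ our proof
stops at $a_n=O(n^{1/2})$. Convergence of the time evolution is not considered.

The proof uses no entropy estimate for the particle system. Its first
ingredient is a bound on the stationary correlations of all orders, with the
critical exponent. The hierarchy of correlations is not closed, but the sign
of the cubic term allows us to improve any polynomial bound until that
exponent is reached. The bound yields a Boltzmann--Gibbs principle with a
polynomially small error. We then absorb the error in a small corrector, and
show that the corrected field has vanishing Fisher information relative to a
regularized $\Phi^4$ measure.

Several tools are borrowed. The comparison of stirring with independent walks
belongs to the correlation function method of \cite{DFL,DP}. The estimate of
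time averages is in the spirit of Maxwell and Woodroofe \cite{MaW}. Bounding
the Fisher information of an invariant measure by the square of a drift goes
back to Bogachev and R\"ockner \cite{BR}. The last step rests on Nelson's
estimate \cite{Sim} and Gross's inequality \cite{Gro}.

Section \ref{sec:model} contains the model and the statements. In Section
\ref{sec:proof} we prove the theorems, assuming four results established
afterwards: the correlation bounds in Section \ref{sec:corr}, the replacement
of the cubic term in Section \ref{sec:repl}, and two lemmata on Fisher
information in Section \ref{sec:fisher}.

\section{Model and results}\label{sec:model}

Let $1\le d\le4$, $\T_n^d=(\Z/n\Z)^d$, $N=n^d$ and $\T^d=(\R/\Z)^d$. For
$\eta\in\{0,1\}^{\T^d_n}$ put $\sigma_x=2\eta(x)-1$. The generator is
$L_n=n^2L^\ex+a_nL^\G$, with
\[
L^\ex f(\eta)=\sum_{x\sim y}\{f(\eta^{x,y})-f(\eta)\},\qquad
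L^\G f(\eta)=\sum_x c_x(\eta)\{f(\eta^x)-f(\eta)\}.
\]
The first sum runs over unordered pairs of neighbours, $\eta^{x,y}$ is $\eta$
with the values at $x$ and $y$ exchanged, and $\eta^x$ is $\eta$ flipped at
$x$. The flip rates are
\[
c_x=\frac1d\sum_{i=1}^d(1-\gamma\sigma_x\sigma_{x-e_i})
(1-\gamma\sigma_x\sigma_{x+e_i}),\qquad \gamma=\gamma_n\in(0,1).
\]
For $d=1$ and $a_n=a$ this is the model of \cite{DL,CLT}. The unique invariant
measure $\mu=\mu^n_{\rm ss}$ is invariant under translations and under
$\sigma\mapsto-\sigma$. The density field and the magnetization are
\[
\mtt Y^n=\frac1{N^{3/4}}\sum_x\Big(\eta(x)-\frac12\Big)\delta_{x/n},
\qquad \mc Y^n=\mtt Y^n(1).
\]
Let $V(y)=\theta y^2+y^4/2$ and $\alpha^*_\theta(dy)=Z^{-1}e^{-2V(y)}dy$.

\begin{theorem}\label{thm1}
Let $d\le3$, $a_n=a>0$, $\theta\in\R$ and
$\gamma_n=\frac12(1-\theta/\sqrt N)$. Then the law of $\mc Y^n$ under
$\mu^n_{\rm ss}$ converges weakly to $\alpha^*_\theta$.
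\end{theorem}

This is a special case of the next theorem, which needs some notation. For
$z\in\Z^d$ let $\Lambda_z=4\sum_i\sin^2(\pi z_i/n)$, and let
\[
G_n(y)=\frac1N\sum_{z\in\T_n^d\setminus\{0\}}
\frac{\cos(2\pi z\cdot y/n)}{\Lambda_z}
\]
be the Green function of $\T^d_n$. Denote by $(A_t)$, with law $\mb P_A$, the
set of occupied sites of the process generated by $L^\ex$ and started from
$A$. Call $\{x-e_i,x,x+e_i\}$ a \emph{segment}, and put $A^*=\{-e_1,0,e_1\}$.
Define
\[
\mf b_n=G_n(e_1)+\frac12G_n(2e_1)
-\frac1{8d}\int_0^{n^2}\mb P_{A^*}(A_s\text{ is a segment})\,ds .
\]
The integrand is at most $C((1+s)^{-d}+N^{-2})$ by Lemma \ref{stir}. The usual
asymptotics of $G_n$ therefore give
\begin{equation}\label{bn}
\mf b_n=\frac n8+O(\log n)\ \ (d=1),\qquad
\mf b_n=\frac3{4\pi}\log n+O(1)\ \ (d=2),
\end{equation}
while $\mf b_n$ has a finite limit $\mf b$ for $d\ge3$. We assume that
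\begin{gather}
C^{-1}\le a_n\le C\,n^{\min\{d/2,\,2-d/2\}},\qquad
\frac{a_n}{\sqrt N}\to\kappa\in[0,\infty),\label{H1}\\
\gamma_n=\frac12\Big(1-\frac{\theta_n}{\sqrt N}+\frac{a_n\mf b_n}{n^2}\Big),
\qquad\theta_n\to\theta\in\R.\label{H2}
\end{gather}
Note that $\kappa=0$ if $d\ge3$.

Let $\Phi_{0,\theta}$ be the law of the constant field whose value has
distribution $\alpha^*_\theta$. For $d\le2$ and $\kappa>0$, let
$\mathbb Q_\kappa$ be the law of the centred Gaussian field $\psi$ on $\T^d$
with zero spatial average and covariance $\frac\kappa2(-\Delta)^{-1}$. Let
$\Phi_{\kappa,\theta}$ be the law of $y+\psi$ under
\begin{equation}\label{Phi}
\frac1Z\exp\Big\{-2\int_{\T^d}:\!V(y+\psi(x))\!:dx\Big\}\,dy\,
\mathbb Q_\kappa(d\psi),
\end{equation}
where the colons indicate that the powers of $\psi$ are Wick ordered. This is
the $\Phi^4_d$ measure on the torus \cite{Sim}.

\begin{theorem}\label{thm2}
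Assume \eqref{H1} and \eqref{H2}. For every $s>d/2$, the law of $\mtt Y^n$
under $\mu^n_{\rm ss}$ converges weakly in $H^{-s}(\T^d)$ to
$\Phi_{\kappa,\theta}$.
\end{theorem}

\begin{remark}\rm
The unshifted choice $\gamma_n=\frac12(1-\theta/\sqrt N)$ corresponds to
$\theta_n=\theta+a_n\mf b_n\sqrt N/n^2$.
\begin{enumerate}
\item With this choice the limit is $\Phi_{0,\theta}$ if $a_n=o(\sqrt n)$ for
$d=1,3$, and if $a_n=o(n/\log n)$ for $d=2$.
\item If $d=1$ and $a_n/\sqrt n\to\kappa>0$, the same choice gives
$\Phi_{\kappa,\theta+\kappa/8}$. Since $\psi(x)$ has variance $\kappa/24$, this
is \eqref{Phi} without Wick ordering, that is, the measure with formal density
$\exp\{-\int(\kappa^{-1}|\phi'|^2+2V(\phi))\}$.
\item If $d=4$ and $a_n=a$, it gives $\Phi_{0,\theta+a\mf b}$, and $\mf b>0$ by
Lemma \ref{counter}. Thus Theorem \ref{thm1} fails for $d=4$.
\end{enumerate}
\end{remark}

The last result concerns the modes orthogonal to constants. For
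$H\in C^\infty(\T^d)$ with $\int H=0$, let
$y^n(H)=N^{-1/2}\sum_xH(x/n)(\eta(x)-1/2)$. Write $\lan\cdot,\cdot\ran$ for
the scalar product of $L^2(\T^d)$.

\begin{theorem}\label{thm3}
Let $d\le 4$ and $a_n=a>0$, and assume \eqref{H2}. Under $\mu^n_{\rm ss}$, the
pair $(\mc Y^n,y^n)$ converges in finite-dimensional distributions to
$(\mc Y,y)$. Here $\mc Y$ has law $\alpha^*_\theta$, and $y$ is an independent
centred Gaussian field with
\[
\E[y(H)y(G)]=\frac14\lan H,G\ran+\frac a2\lan H,(-\Delta)^{-1}G\ran .
\]
\end{theorem}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}
\label{sec:proof}

From now on \eqref{H1} and \eqref{H2} hold and $n$ is large. We write
$F\lesssim G$ if for every $\delta>0$ there is $C_\delta$ such that
$F\le C_\delta n^\delta G$. Constants may depend on the degrees and the
exponents involved, but not on $n$, sites, frequencies or times. The norm of
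$L^q(\mu)$, or of $L^q$ for the stationary process, is $\|\cdot\|_q$, and
$\|\cdot\|=\|\cdot\|_2$. Put
\begin{gather*}
\lambda=N^{-1/4},\qquad \e=\frac{a_n}{n^2+2\gamma a_n/d},\qquad
t_*=\frac1{\e\lambda^2},\qquad \mf m=2(2\gamma-1),\\
\bar p(t)=(1+t)^{-d/2}+N^{-1},\qquad \lambda(t)=\lambda+\bar p(t)^{1/2}.
\end{gather*}
Checking each dimension, \eqref{bn}--\eqref{H2} give
\begin{equation}\label{par}
\e\le C\min\{n^{-1},\lambda^2\},\quad \frac{n^2}C\le t_*\le Cn^4,\quad
|\mf m|\lesssim\lambda^2,\quad \e\int_0^{t_*}\bar p(s)\,ds\lesssim\lambda^2,
\end{equation}
and $t_*\ge n^3/C$ if $d\ge3$.

We work with the generator $\mc L=(\e/a_n)L_n=(1-2\gamma\e/d)L^\ex+\e L^\G$.
Let $\sigma_A=\prod_{x\in A}\sigma_x$ and
$h_x=d^{-1}\sum_i\sigma_{x-e_i}\sigma_x\sigma_{x+e_i}$, and let $\Delta_n$ be
the unscaled graph Laplacian. We have
$L^\G\sigma_x=(2\gamma/d)\Delta_n\sigma_x+\mf m\sigma_x-2\gamma^2h_x$ and
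$L^\G\sigma_A=\sum_{x\in A}\sigma_{A\setminus\{x\}}L^\G\sigma_x$. Hence
$\mc L=L^\ex+\e\mc B$, where
\begin{equation}\label{B}
\mc B\sigma_A=\mf m|A|\sigma_A
+\frac{4\gamma}d\sum_{\{x,y\}\subset A,\ x\sim y}
(\sigma_{A\setminus\{x,y\}}-\sigma_A)
-2\gamma^2\sum_{x\in A}\sigma_{A\setminus\{x\}}h_x .
\end{equation}
Let $T_t=e^{t\mc L}$, which is a contraction of $L^2(\mu)$, and let $p_t$ be
the kernel of $e^{t\Delta_n}$. For $F$ on $\T^d_n$, set
$\hat F(z)=N^{-1}\sum_xe^{-2\pi iz\cdot x/n}F_x$. The Fourier coefficients of
$\mtt Y^n$ are $\hat\sigma(z)/2\lambda$, and
\begin{equation}\label{mode}
\mc L\hat\sigma(z)=(\e\mf m-\Lambda_z)\hat\sigma(z)-2\gamma^2\e\hat h(z).
\end{equation}

The following a priori estimate is proved in Section \ref{sec:corr}.

\begin{proposition}\label{corr}
For each $k\ge1$, uniformly in $|A|=k$ and $t\ge0$,
\[
|\mu(\sigma_A)|\lesssim\lambda^k,\qquad \|T_t\sigma_A\|\lesssim\lambda(t)^k .
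\]
In particular $\|T_t\sigma_A\|\lesssim\lambda^k$ for $t\ge n$.
\end{proposition}

The first bound compares $\mu$ with the product measure $\nu$ of mean spin
$\lambda$. Let $F=\sum_Bf(B)\sigma_B$ have bounded degree, and let
$F^+=\sum_Bf^+(B)\sigma_B$ with $f^+\ge|f|$. Expanding the power and using
$\nu(\sigma_B)=\lambda^{|B|}$, we get
\begin{equation}\label{dom}
\|F\|_q\lesssim\|F^+\|_{L^q(\nu)}\qquad\text{for even }q.
\end{equation}
Under $\nu$, local functions have finite range of dependence. The
Marcinkiewicz--Zygmund inequality thus gives, for weights
$0\le\pi\le C\bar p(t)$ with $\sum_x\pi(x)\le C$,
\begin{equation}\label{MZ}
\Big\|\sum_x\pi(x)\sigma_x\Big\|_{L^q(\nu)}\le C\lambda(t),\qquad
\Big\|\sum_x\pi(x)h_x\Big\|_{L^q(\nu)}\le C\bar p(t)^{1/2}.
\end{equation}
In the same way, for fixed $y\ne0$ and $|f|\le1$,
\begin{equation}\label{static}
\|\hat\sigma(z)\|_q\lesssim\lambda,\qquad\|\hat h(z)\|\lesssim\lambda^2,\qquad
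\Big\|\frac1N\sum_xf(x)\sigma_x\sigma_{x+y}\Big\|\lesssim\lambda^2 .
\end{equation}

We next reduce the field to its slow modes. Put
\[
K=n^{1/100},\quad \tau=\frac{t_*}K,\quad\omega_z=1+t_*\Lambda_z,\quad
\mc Z=\{z\in\Z^d:|z|_\infty\le n/2,\ \omega_z\le K^2\}.
\]
By \eqref{par}, $\omega_z\ge(1+|z|^2)/C$ on $\mc Z$, and $\mc Z=\{0\}$ if
$d\ge3$. Consequently
\begin{equation}\label{K}
D:=|\mc Z|\le CK^2,\quad\sum_{z\in\mc Z}\omega_z^{-1}\le C\log n,\quad
\bar p(\tau)\le CK^2\lambda^4,\quad\lambda\le K^{-25}.
\end{equation}
Let $\V\subset L^2(\T^d)$ be the $D$-dimensional space of real trigonometric
polynomials with frequencies in $\mc Z$. Denote its norm by $|\cdot|$ and the
projection onto it by $\Pi$. Let $\ms A$ and $\ms P$ be the Fourier
multipliers $t_*\Lambda_z$ and $e^{-\tau\Lambda_z}$ on $\V$, and let
$Y=\Pi\mtt Y^n$.

Set $u=p_\tau*\sigma$. Frequencies of $\T^d_n$ outside $\mc Z$ satisfy
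$\tau\Lambda_z\ge K-1$, so $u_x/2\lambda=\ms PY(x/n)+O(n^{-10})$ for every
configuration. Trigonometric polynomials of degree less than $n$ have the same
average on the lattice and on $\T^d$. Writing
$[f]_q=(\E\int_{\T^d}|f|^q)^{1/q}$, we deduce from \eqref{dom} and \eqref{MZ}
that
\begin{equation}\label{PY}
[\ms PY]_q\lesssim1\qquad\text{for every }q<\infty.
\end{equation}

\begin{lemma}\label{high}
For $s>d/2$, $\mu(\|\mtt Y^n-Y\|^2_{H^{-s}})\to0$.
\end{lemma}

\begin{proof}
The carr\'e du champ of $\hat\sigma(z)$ is at most $C(\Lambda_z+\e)/N$. By
Proposition \ref{corr},
$|\mu(\hat\sigma(-z)\hat h(z))|\lesssim\lambda^4+\lambda^2/N$. Therefore
$\mu(\mc L|\hat\sigma(z)|^2)=0$ and \eqref{mode} give
$\Lambda_z\|\hat\sigma(z)\|^2\lesssim(\Lambda_z+\e)\lambda^4$. For
$z\notin\mc Z$ with $|z|_\infty\le n/2$, it follows that
$\|\hat\sigma(z)/\lambda\|^2\lesssim\lambda^2+(t_*\Lambda_z)^{-1}\le CK^{-2}$.
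By \eqref{static}, the remaining frequencies contribute $\lesssim n^{d-2s}$.
\end{proof}

Given a number $\vartheta_n$, define on $\V$
\[
U(\varphi)=\int_{\T^d}\Big\{\frac12(\ms P\varphi)^4
+(\vartheta_n-3v_n)(\ms P\varphi)^2\Big\},\qquad
\mc H(\varphi)=\frac12\lan\varphi,\ms A\varphi\ran+U(\varphi),
\]
where
\[
v_n=\sum_{z\in\mc Z\setminus\{0\}}\frac{e^{-2\tau\Lambda_z}}{2t_*\Lambda_z}
\le C\log n .
\]
The next result, proved in Section \ref{sec:repl}, identifies the drift of
$Y$.

\begin{proposition}\label{repl}
There is a sequence $\vartheta_n\to\theta$ such that the $\V$-valued function
$\ms e=t_*\mc LY+\nabla\mc H(Y)$ satisfies, for $z\in\mc Z$,
\[
\big\|\hat{\ms e}(z)+\gamma^2\lambda^{-3}\big(\hat h(z)-T_\tau\hat h(z)\big)
\big\|\lesssim\sqrt{\omega_z/K}.
\]
\end{proposition}

The term $\hat h-T_\tau\hat h$ is small only after integration in time. Let
$(\sigma(t))_{t\in\R}$ be the stationary process with generator $\mc L$.

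\begin{lemma}\label{time}
For $1\le s_0\le t_*$, $t>0$ and every $z$,
\[
\Big\|\int_0^t\big(\hat h(z)-T_{s_0}\hat h(z)\big)(\sigma(r))\,dr\Big\|^2
\lesssim t\,(s_0\lambda^6+n^{2/3}\lambda^4).
\]
\end{lemma}

\begin{proof}
For any $F$ and $s>0$, we claim that
\begin{equation}\label{cob}
\Big\|\int_0^t(F-T_sF)(\sigma(r))\,dr\Big\|\le4\sqrt{st}\,\|F\|.
\end{equation}
This is clear if $t\le s$. Otherwise let $\Psi=\int_0^sT_rF\,dr$, so that
$\mc L\Psi=T_sF-F$. In Dynkin's formula for $\Psi$, the boundary terms have
norm at most $2s\|F\|$. The martingale has squared norm
$-2t\,{\rm Re}\,\mu(\bar\Psi\mc L\Psi)\le4st\|F\|^2$. This proves \eqref{cob}.

Let $s_j=2^{-j}s_0$, and choose $j_0$ with $s_{j_0}\in(1/2,1]$. Then
\[
\hat h-T_{s_0}\hat h=(1-T_{s_{j_0}})\hat h
+\sum_{j=1}^{j_0}(1-T_{s_j})T_{s_j}\hat h .
\]
There are $O(\log n)$ terms. By \eqref{static} and Proposition \ref{corr},
$s\|T_s\hat h\|^2\lesssim s\min\{\lambda^4,\lambda(s)^6\}$. Distinguishing
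$s\le n^{2/3}$ from $s>n^{2/3}$ bounds this by
$C(s\lambda^6+n^{2/3}\lambda^4)$. Now apply \eqref{cob} to each term.
\end{proof}

The last two ingredients are proved in Section \ref{sec:fisher}. For a
probability density $f$ on $\R^D$, put
$I(f|\mc H)=\int|\frac12\nabla\log f+\nabla\mc H|^2f$.

\begin{lemma}\label{fisher}
Let $(X_t,\ms b_t,\ms k_t)$ be a bounded stationary adapted process, where
$X_t,\ms b_t\in\R^D$ and $\ms k_t$ is a finite measure on $\{|j|\le J\}$.
Suppose that for every smooth $F$,
\[
F(X_t)-\int_0^t\Big\{\ms b_s\cdot\nabla F(X_s)
+\int\big[F(X_s+j)-F(X_s)-j\cdot\nabla F(X_s)\big]\ms k_s(dj)\Big\}ds
\]
is a martingale, and put $\Gamma=\int jj^{\sf T}\ms k_0(dj)$. Let
$\varrho\ge J\sqrt D$, let $\xi$ be an independent standard Gaussian vector,
and let $f$ be the density of $\widetilde X=X_0+\varrho\xi$. Then, for every
polynomial $\mc H$ and with an absolute constant $C$,
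\[
I(f|\mc H)\le C\,\E\Big[|\ms b_0+\nabla\mc H(\widetilde X)|^2
+\varrho^{-2}\|\Gamma-{\rm Id}\|^2_{\rm HS}
+\varrho^{-4}J^2D^2({\rm tr}\,\Gamma)^2\Big].
\]
\end{lemma}

\begin{lemma}\label{stab}
Let $\vartheta_n\to\theta$, and let $f_n$ be the density on $\V$ of the sum of
a bounded vector and an independent non-degenerate Gaussian vector. If
$I(f_n|\mc H)\to0$, then $f_n(\varphi)d\varphi$ converges weakly to
$\Phi_{\kappa,\theta}$ in $H^{-s}(\T^d)$ for every $s>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm2}]
Evaluate $Y$ and $\ms e$ along $\sigma(t_*t)$. Then
$dY_t=(-\nabla\mc H(Y_t)+\ms e_t)dt+dM_t$, where $M$ is a martingale.

\smallskip\noindent\emph{The noise.}
The jumps of $M$ have norm at most $J=2\sqrt D\lambda^3$. For $\varphi\in\V$,
the predictable bracket of $\lan\varphi,M\ran$ grows at the rate
\[
\lan\varphi,\Gamma\varphi\ran=\frac1N\sum_xc_x\,\varphi(x/n)^2
+\lan\varphi,\Gamma^\ex\varphi\ran,\qquad
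0\le\Gamma^\ex\le\lambda^2\ms A\le\lambda^2K^2 .
\]
The function $c_x-1$ is a combination of monomials of degree two. By
\eqref{static} and \eqref{K},
\begin{equation}\label{noise}
\Gamma\le C\,{\rm Id},\qquad
\E\|\Gamma-{\rm Id}\|^2_{\rm HS}\lesssim K^6\lambda^4 .
\end{equation}

\noindent\emph{The corrector.}
Define
\[
\zeta_t=\int_{-\infty}^te^{-(t-s)(1+\ms A)}\ms e_s\,ds,\qquad X_t=Y_t-\zeta_t .
\]
These processes are stationary, and bounded for each $n$. Let $F_t$ be
$\lambda^{-3}(\hat h(z)-T_\tau\hat h(z))$ evaluated at $\sigma(t_*t)$. Lemma
\ref{time} gives
$\|\int_0^tF_sds\|^2\lesssim t(K^{-1}+n^{2/3}\e)\le Ct/K$. Moreover,
\[
\int_{-\infty}^0e^{\omega s}F_s\,ds
=\omega\int_0^\infty e^{-\omega t}\int_{-t}^0F_s\,ds\,dt .
\]
Together with Proposition \ref{repl}, this shows that
$\|\hat\zeta_0(z)\|^2\lesssim(K\omega_z)^{-1}$. Summing over $z$,
\begin{equation}\label{zeta}
[\zeta_0]_2\lesssim K^{-1/2}.
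\end{equation}

We also need higher moments. By construction,
\begin{equation}\label{X}
dX_t=\ms b_t\,dt+dM_t,\qquad \ms b=-(1+\ms A)X+Y-\nabla U(Y).
\end{equation}
Hence
$X_0=\int_{-\infty}^0e^{s(1+\ms A)}\{(Y_s-\nabla U(Y_s))ds+dM_s\}$. By
\eqref{static} and \eqref{PY}, every Fourier coefficient of $Y-\nabla U(Y)$
has $L^q$ norm $\lesssim1$. The drift therefore contributes
$\lesssim\sum_z\omega_z^{-1}\lesssim1$ to $\|\ms PX_0(x)\|_q$, for each
$x\in\T^d$. The martingale contribution has jumps at most $\sqrt DJ\le1$ and,
by \eqref{noise}, bracket at most $C\sum_z\omega_z^{-1}$. The
Burkholder--Rosenthal inequality gives $[\ms PX_0]_q\lesssim1$. In particular
$[\ms P\zeta_0]_8\lesssim1$, and interpolation with \eqref{zeta} yields
$[\ms P\zeta_0]_4\lesssim K^{-1/6}$.

\smallskip\noindent\emph{Conclusion.}
Take $\varrho=K^{-4}$ and $\widetilde X=X_0+\varrho\xi$. By \eqref{X},
\[
\ms b_0+\nabla\mc H(\widetilde X)=\zeta_0+\varrho\ms A\xi
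+\nabla U(\widetilde X)-\nabla U(Y_0).
\]
We have $[\varrho\ms A\xi]_2\le C/K$ and $[\varrho\ms P\xi]_8\le CK^{-3}$. By
H\"older's inequality,
\[
[\nabla U(\widetilde X)-\nabla U(Y_0)]_2
\le C[\ms P(\widetilde X-Y_0)]_4
\big([\ms P\widetilde X]_8^2+[\ms PY_0]_8^2+\log n\big)\lesssim K^{-1/6}.
\]
Lemma \ref{fisher} and \eqref{noise} show that the density $f_n$ of
$\widetilde X$ satisfies
\[
I(f_n|\mc H)\lesssim K^{-1/3}+K^{14}\lambda^4+K^{26}\lambda^6\le 3K^{-1/3}.
\]
By Lemma \ref{stab}, the law of $\widetilde X$ converges to
$\Phi_{\kappa,\theta}$. Finally,
$\mtt Y^n-\widetilde X=(\mtt Y^n-Y_0)+\zeta_0-\varrho\xi$ tends to zero in
$H^{-s}$ in probability, by Lemma \ref{high} and \eqref{zeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $\kappa=0$ and $\theta_n=\theta+a\mf b_n\sqrt N/n^2$. This tends to
$\theta$ for $d\le3$. Apply Theorem \ref{thm2} to the test function $1$.
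\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By linearity it suffices to consider one function $H$. Now
$\e\asymp n^{-2}$. Let $t=Kn^2$. Lemma \ref{time} with $s_0=n$, the bound
$\|T_n\hat h\|\lesssim\lambda^3$ and \eqref{static} give, for $s\le t$ and
every $z$,
\begin{equation}\label{fast}
\e\lambda^{-2}\Big\|\int_0^s\big(\mf m\hat\sigma(z)-2\gamma^2\hat h(z)\big)
(\sigma(r))\,dr\Big\|\lesssim Kn^{-1/4}.
\end{equation}
Integration by parts gives the same bound with the weight
$e^{-(t-r)\Lambda_z}$ inserted.

Let $H_s=p_s*H(\cdot/n)$. Since $H$ is smooth with zero mean,
$\max|H_t|\le Cn^{-10}$ and the Fourier coefficients of $H$ are summable.
Dynkin's formula, \eqref{mode} and \eqref{fast} then show that $y^n(H)$ at
time $t$ equals $\mc M_t+o(1)$ in $L^2$. Here $(\mc M_s)_{s\le t}$ is a
martingale with $\mc M_0=0$, with jumps $O(N^{-1/2})$, and with bracket
\[
\int_0^t\frac1N\Big\{\frac{1-2\gamma\e/d}2\sum_{x\sim y}(1-\sigma_x\sigma_y)
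(H_s(x)-H_s(y))^2+\e\sum_xc_xH_s(x)^2\Big\}ds,
\]
the spins being taken at time $t-s$. We have $|H_s|\le C$ and
$|H_s(x)-H_s(y)|\le C/n$. By \eqref{static}, the terms containing spins have
norm $\lesssim K\lambda^2$. So the bracket converges in probability to
\[
\int_0^\infty\Big\{\frac12|\nabla e^{s\Delta}H|^2+a|e^{s\Delta}H|^2\Big\}ds
=\frac14\lan H,H\ran+\frac a2\lan H,(-\Delta)^{-1}H\ran .
\]
The martingale central limit theorem \cite[Theorem VIII.3.33]{JS} applies. It
still applies after multiplying the law by a uniformly bounded density that
depends only on $\sigma(0)$. Thus $\mc M_t$ is asymptotically Gaussian and
independent of $\mc Y^n(\sigma(0))$.

Finally, $\mc Y^n(\sigma(t))-\mc Y^n(\sigma(0))\to0$ in $L^2$. Indeed, its
drift is controlled by \eqref{fast} with $z=0$, and its martingale part has
bracket at most $Ct/t_*\le CK\lambda^2$. Stationarity and Theorem \ref{thm2}
finish the proof.
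\end{proof}

\section{Proof of Proposition \ref{corr}}\label{sec:corr}

We use the following standard bounds, where $|x|$ is the distance to $0$ in
$\T^d_n$:
\begin{equation}\label{heat}
\begin{gathered}
p_t\le C\bar p(t),\qquad\sum_y|y|p_t(y)\le C\sqrt t,\\
\sum_y|p_t(y+x)-p_t(y)|\le\frac{C|x|}{\sqrt{1+t}},\qquad
\sum_{x\sim y}(p_t(x)-p_t(y))^2\le\frac{C\bar p(t)}t .
\end{gathered}
\end{equation}
Let $S_t=e^{tL^\ex}$. By self-duality $S_t\sigma_A=\mb E_A[\sigma_{A_t}]$, and
\begin{equation}\label{duh}
T_t\sigma_A=S_t\sigma_A+\e\int_0^tT_{t-s}\mc BS_s\sigma_A\,ds .
\end{equation}
Let $\chi(A)$ be the indicator that $A$ contains two neighbours. By \eqref{B},
if $|A|=k$, then $\mc B\sigma_A$ is a sum of a bounded number of monomials of
three kinds:
\begin{equation}\label{kinds}
\begin{array}{ll}
\text{degree }k+2,&\text{with coefficients }O(1);\\
\text{degree }k,&\text{with coefficients }O(|\mf m|+\chi(A));\\
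\text{degree }k-2,&\text{with coefficients }O(\chi(A)).
\end{array}
\end{equation}
Below, $\sum^{\neq}$ denotes a sum over tuples of distinct sites.

\begin{lemma}\label{stir}
Let $A=\{x_1,\dots,x_k\}$ and $\pi(y)=\sum_{x\in A}p_t(y-x)$.

{\rm(i)} For every $B$, $\mb P_A(B\subset A_t)\le\prod_{y\in B}\pi(y)$. Hence
$\mb E_A[\chi(A_t)]\le C\bar p(t)$ and
$\mb P_A(A_t\text{ is a segment})\le C\bar p(t)^2$.

{\rm(ii)} If $t\le t_*$ and $f$ is a function of $k$-element sets with
$|f|\le1$, then
\[
\Big|\mb E_A[f(A_t)]-\sum\nolimits^{\neq}_{y_1,\dots,y_k}
\prod_ip_t(y_i-x_i)\,f(\{y_1,\dots,y_k\})\Big|
\lesssim(1+t)^{-1/2}+N^{-1}.
\]
\end{lemma}

\begin{proof}
The first inequality of (i) is Liggett's comparison with independent walks
\cite[Proposition VIII.1.7]{Lig}, combined with self-duality. The other two
follow from $\pi\le C\bar p(t)$ and $\sum\pi=k$.

For (ii), let $F_t(x_1,\dots,x_k)$ be the sum in the statement, defined for
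all tuples. It is symmetric and solves the equation of $k$ independent walks.
At a tuple of distinct sites, the difference between $\partial_sF_s$ and the
exclusion generator applied to $F_s$ is a sum over the pairs $x_i\sim x_j$.
Displaying only these two variables, each term equals
\[
F_s(x_i,x_i)+F_s(x_j,x_j)-F_s(x_i,x_j)-F_s(x_j,x_i).
\]
This mixed difference is at most $C/(1+s)$ in absolute value, by \eqref{heat}.
Duhamel's formula and (i) bound the left-hand side of (ii) by
$C\int_0^t\bar p(t-s)(1+s)^{-1}ds$, which gives the claim.
\end{proof}

\begin{lemma}\label{boot}
For every $k$, $r_k:=\max_{|A|=k}|\mu(\sigma_A)|\lesssim\lambda^k$.
\end{lemma}

\begin{proof}
We have $r_0=1$, and $r_k=0$ for odd $k$. Let $\alpha$ be the infimum of the
non-negative exponents such that $r_k\lesssim(n^\alpha\lambda)^k$ for all $k$.
Since $r_k\le1$, we have $\alpha\le d/4$. By the definition of $\lesssim$, the
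infimum is attained. Suppose that $\alpha>0$. Fix $0<\delta<\alpha/10$ and put
\[
\beta=n^\alpha\lambda,\qquad b=n^{(3\alpha+6\delta)/4}\lambda,\qquad
t=\frac{n^{-\delta}}{\e\beta^2},\qquad s=n^{-\delta}t .
\]
Then $\lambda\le b\le\beta\le1$ and $n^{1-2\delta}/C\le s\le t\le t_*$. We
shall prove that $r_k\lesssim b^k$ for all $k$, which contradicts the
minimality of $\alpha$.

By \eqref{par}, $s^{-1}\le Cn^{2\delta+2\alpha-2}$. For $d=4$ we also have
$s^{-1}\le Cn^{2\delta-2}$, because $\e\le Cn^{-2}$. In all cases
\begin{equation}\label{bb}
n^{2\delta}\bar p(s)\le Cb^4 .
\end{equation}
For even $k\ge2$, define
\[
\mc E_k=n^{-\delta/2}r_k+n^{-\delta}\beta^{-2}r_{k+2}
+\sum_{j=1}^{k/2}b^{2j}r_{k-2j}.
\]
We write $F\approx F'$ if $|F-F'|\lesssim\mc E_k$, and set
$u_t=p_t*\sigma$.

\smallskip\noindent\emph{Step 1: correlations and smoothed spins.}
Let $A=\{x_1,\dots,x_k\}$. Integrate \eqref{duh} against $\mu$. By
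\eqref{kinds}, Lemma \ref{stir}(i) and \eqref{par},
\[
|\mu(\sigma_A)-\mu(S_t\sigma_A)|\lesssim
\e t(|\mf m|r_k+r_{k+2})+\lambda^2(r_k+r_{k-2})\lesssim\mc E_k .
\]
Lemma \ref{stir}(ii) then gives
\[
\mu(\sigma_A)\approx Q(x_1,\dots,x_k):=\sum\nolimits^{\neq}
\prod_ip_t(y_i-x_i)\,\mu(\sigma_{y_1}\cdots\sigma_{y_k}).
\]
Suppose that $y_1,\dots,y_k$ are independent, with laws that are translates of
$p_t$. The monomial $\sigma_{y_1}\cdots\sigma_{y_k}$ has degree $k-2j$ only if
$j$ disjoint pairs of these points coincide. This has probability at most
$C\bar p(t)^j\le Cb^{2j}$. Therefore
$Q(x_1,\dots,x_k)\approx\mu(\prod_iu_t(x_i))$ for all tuples. Similarly, for
even $m$ and $t'\in\{s,t\}$,
\begin{equation}\label{mom}
\mu(u_{t'}(0)^m)\le C\sum_{j=0}^{m/2}b^{2j}r_{m-2j}.
\end{equation}
Put $Q_k=Q(0,\dots,0)$. H\"older's inequality and \eqref{heat} give
\begin{gather}
(r_k-Q_k)_+\lesssim\mc E_k,\qquad Q_k\approx\mu(u_t(0)^k),\label{s1a}\\
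|\mu(\sigma_A)-Q_k|\lesssim\mc E_k+r_k\,t^{-1/2}\sum_{x\in A}|x| .\label{s1b}
\end{gather}

\noindent\emph{Step 2: the cubic term.}
Let $k\ge4$, and define
\[
\Theta=\mu\big(u_s(0)^{k-3}\,(p_s*h)(0)\big).
\]
This is the mean of
$\mu(\sigma_{y_1}\cdots\sigma_{y_{k-3}}\sigma_{y-e}\sigma_y\sigma_{y+e})$,
where $y$ and the $y_i$ are independent with law $p_s$, and $e$ is uniform on
$\{e_1,\dots,e_d\}$. Every coincidence involves some $y_i$. So the monomial
has degree $k-2j$ with probability at most $C\bar p(s)^j$. When it has degree
$k$ we use \eqref{s1b}, where the mean of $\sum|x|$ is at most $C\sqrt s$.
Since $\sqrt{s/t}=n^{-\delta/2}$, $|Q_k|\le r_k$ and
$\bar p(s)\le Cn^{-\delta/2}$, we obtain $\Theta\approx Q_k$.

On the other hand, $\mu(\mc Lu_s(0)^{k-2})=0$ and
$\mc Lu_s=\Delta_nu_s+\e\mf mu_s-2\gamma^2\e\,p_s*h$. By \eqref{heat}, the
jumps of $u_s(0)$ are at most $C\bar p(s)$, and its carr\'e du champ is at
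most $C\bar p(s)(s^{-1}+\e)$. Translation invariance and the monotonicity of
$v\mapsto v^{k-3}$ give $\mu(u_s(0)^{k-3}\Delta_nu_s(0))\le0$. Taylor's
formula now yields
\[
2\gamma^2\Theta\le|\mf m|\,\mu(u_s(0)^{k-2})
+C\bar p(s)\Big(1+\frac1{\e s}\Big)\mu\big((|u_s(0)|+\bar p(s))^{k-4}\big).
\]
As $(\e s)^{-1}\le n^{2\delta}$, the right-hand side is $\lesssim\mc E_k$ by
\eqref{bb} and \eqref{mom}. With \eqref{s1a} we conclude that
$r_k\lesssim\mc E_k$ for even $k\ge4$. For $k=2$, \eqref{s1a} and \eqref{mom}
give
\[
r_2\lesssim\mc E_2+\mu(u_t(0)^4)^{1/2}
\lesssim\mc E_2+(r_4+b^2r_2+b^4)^{1/2}.
\]

\noindent\emph{Step 3: closing the hierarchy.}
Let $R_k=r_k/b^k$ and $\varsigma=n^{-\delta}(b/\beta)^2\le n^{-\delta}$.
Absorbing the terms in $R_k$ on the left, we have shown that
\[
R_2\lesssim1+R_4^{1/2}+\varsigma R_4,\qquad
R_k\lesssim\varsigma R_{k+2}+\sum_{j<k}R_j\quad(k\ge4).
\]
For $k=4$ these give $R_2+R_4\lesssim1+\varsigma R_6$. By induction and
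absorption, $\sum_{j\le k}R_j\lesssim1+\varsigma R_{k+2}$ for all even
$k\ge4$. Iterate this $m$ times and use $r_{k+2m}\lesssim\beta^{k+2m}$:
\[
R_k\lesssim1+\varsigma^m(\beta/b)^{k+2m}=1+n^{-\delta m}(\beta/b)^k .
\]
For $m$ large, the right-hand side is bounded. Hence $r_k\lesssim b^k$ for all
$k$.
\end{proof}

Lemma \ref{boot} is the first bound of Proposition \ref{corr}, so \eqref{dom}
and \eqref{static} are now available. We turn to the second bound.

\begin{lemma}\label{free}
For $|A|=k$ and $t\ge0$,
\[
\|S_t\sigma_A\|\lesssim\lambda(t)^k,\qquad
\|\mc BS_t\sigma_A\|\lesssim\lambda(t)^{k-1}\bar p(t)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be as in Lemma \ref{stir}, and put $\pi(F)=\sum_x\pi(x)F_x$. By
Lemma \ref{stir}(i), the coefficients of $S_t\sigma_A$ are dominated by those
of $\pi(\sigma)^k$. By \eqref{B}, those of $\mc BS_t\sigma_A$ are dominated in
absolute value by the coefficients of
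\[
C\Big\{|\mf m|\pi(\sigma)^k
+\pi(\sigma)^{k-2}\sum_{x\sim y}\pi(x)\pi(y)(1+\sigma_x\sigma_y)
+\pi(\sigma)^{k-1}\pi(h)\Big\},
\]
the middle term being absent if $k=1$. The sum over $x\sim y$ is at most
$C\bar p(t)$, and $|\mf m|\lesssim\lambda^2\le\bar p(t)^{1/2}$. Apply
\eqref{dom}, \eqref{MZ} and H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{corr}]
The function $\ell_k(t)=\max_{|A|=k}\|T_t\sigma_A\|$ is non-increasing and at
most $1$. Put $\ell_0=1$ and $\ell_{-1}=0$. Fix $0<\delta\le1/2$ and let
$t\le n^{1-\delta}$, so that $\e t\le Cn^{-\delta}$ and
$\lambda^2\le n^{-\delta}$.

In \eqref{duh}, for $s\ge t/2$ use the contraction property and Lemma
\ref{free}. For $s\le t/2$ use \eqref{kinds}, Lemma \ref{stir}(i) and
\eqref{par}. This gives
\[
\ell_k(t)\lesssim\lambda(t)^k
+n^{-\delta}\{\ell_{k+2}(t/2)+\ell_k(t/2)\}+\lambda^2\ell_{k-2}(t/2).
\]
Since $\lambda\le\lambda(t/2)\le C\lambda(t)$, induction on $m$ shows that
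$\ell_k(t)\lesssim\lambda(t)^k+n^{-m\delta}$ for all $k$ and $m$. Hence
$\ell_k(t)\lesssim\lambda(t)^k$ for $t\le n^{1-\delta}$. For larger $t$,
$\ell_k(t)\le\ell_k(n^{1-\delta})\lesssim n^{k\delta}\lambda^k$. As $\delta$
is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Proposition \ref{repl}}\label{sec:repl}

Let $|B|=3$. By \eqref{B}, the part of degree one of $\mc B\sigma_B$ has the
form $\sum_{y\in B}w(B,y)\sigma_y$, with $|w(B,y)|\le C\chi(B)$ and
\[
w(B):=\sum_{y\in B}w(B,y)=\frac{4\gamma}d\,\#\{\{x,y\}\subset B:x\sim y\}
-\frac{2\gamma^2}d\,\mb 1\{B\text{ is a segment}\}.
\]
These terms shift the critical point. Define
\[
\mf c=\int_0^{\tau-n}\mb E_{A^*}[w(A_s)]\,ds .
\]

\begin{lemma}\label{counter}
We have $\e\mf c=4\e\mf b_n-12\lambda^2v_n+o(\lambda^2)$. Moreover, $\mf b>0$
if $d=4$.
\end{lemma}

\begin{proof}
Replacing $\tau-n$ by $\tau$ changes $\e\mf c$ by at most
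$C\e n\bar p(\tau)=o(\lambda^2)$. On the interval between $\tau$ and $n^2$ we
have $\bar p\le CK^2\lambda^4$. By Lemma \ref{stir}(i) and \eqref{par}, the
segment term may thus be integrated up to $n^2$, at a cost
$\lesssim K^2\lambda^6$.

For the pair term, realize $A_s$ by three stirring particles. Let $Z_s$ be the
difference of two of them, and let $y=Z_0$. On even functions, the generator
$\mc A$ of $Z$ is $2\Delta_n$ with the jumps to $0$ suppressed. The function
$f_t=\int_0^tp_{2r}\,dr$ is even and solves
$\partial_tf_t=2\Delta_nf_t+\mb 1_{\{0\}}$. Hence, for $x\ne0$,
\[
(\partial_t-\mc A)f_t(x)=2\{f_t(0)-f_t(e_1)\}\mb 1\{x\sim0\}
=\frac{1-p_{2t}(0)}{2d}\,\mb 1\{x\sim0\}.
\]
By Duhamel's formula and Lemma \ref{stir}(i),
\[
\int_0^\tau\mb P(Z_s\sim0)\,ds=2d\,f_\tau(y)
+O\Big(\int_0^\tau\bar p(\tau-s)\bar p(s)\,ds\Big).
\]
Multiplied by $\e$, the error is
$\lesssim\lambda^2\bar p(\tau)\le CK^2\lambda^6$. In Fourier variables,
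\[
f_\tau(y)=\frac\tau N+\frac12G_n(y)-\frac1N\sum_{z\ne0}
\cos\Big(\frac{2\pi z\cdot y}n\Big)\frac{e^{-2\tau\Lambda_z}}{2\Lambda_z}.
\]
For $|y|\le2$, replacing the cosine by $1$ costs $O(p_{2\tau}(0))$. The
frequencies outside $\mc Z$ contribute $O(n^{-10})$. Since
$\e/N=\lambda^2/t_*$, we get
\[
\e f_\tau(y)=\frac\e2G_n(y)-\lambda^2v_n+o(\lambda^2).
\]
Up to sign, the three initial differences are $e_1$, $e_1$ and $2e_1$. So the
pair term contributes
$8\gamma\e\{2f_\tau(e_1)+f_\tau(2e_1)\}+o(\lambda^2)$. All terms are
$\lesssim\lambda^2$, and $|\gamma-\frac12|\lesssim\lambda^2$. We may therefore
replace $\gamma$ by $1/2$, which proves the expansion.

If $d=4$, then $v_n=0$ and $\e\asymp\lambda^2$, so $\mf c\to4\mf b$. A segment
contains two pairs of neighbours, whence $w\ge0$ and $w(A^*)\ge1/C$. It
follows that $\mf c\ge1/C$.
\end{proof}

Recall that $u=p_\tau*\sigma$.

\begin{lemma}\label{BG}
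For $z\in\mc Z$,
\[
\big\|T_\tau\hat h(z)-\widehat{u^3}(z)-\e\mf c\,\hat\sigma(z)\big\|
\lesssim\lambda^3\sqrt{\omega_z/K}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{duh} with $t=\tau$ to a segment $A$ centred at $x$. By lattice
symmetry, $\mf c$ does not depend on the direction of the segment. Note that
$\lambda(s)\le C\lambda$ for $s\ge\tau/2$.

\smallskip\noindent\emph{The stirring term.}
Let $f(B)=\mb P_A(A_\tau=B)-6\prod_{y\in B}p_\tau(y-x)$ for $|B|=3$. Lemma
\ref{stir}(ii) and \eqref{heat} give $\sum_B|f(B)|\lesssim n^{-2/3}$. Lemma
\ref{stir}(i) gives $|f(B)|\le C\prod_{y\in B}\pi(y)$. So, for every $B$,
\[
\sum_{B'}|f(B')|\,\lambda^{|B\triangle B'|}
\le C\sum_{j=0}^3\bar p(\tau)^j\lambda^{6-2j}\le C\lambda^6 .
\]
By Lemma \ref{boot}, $\|\sum_Bf(B)\sigma_B\|\lesssim n^{-1/3}\lambda^3$.
Separating the diagonal terms of $u_x^3$,
\[
S_\tau\sigma_A-u_x^3=\sum_Bf(B)\sigma_B-3p_{2\tau}(0)u_x
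+2\sum_yp_\tau(y-x)^3\sigma_y .
\]
The last two terms have norm $\lesssim\bar p(\tau)\lambda$. Thus
$\|S_\tau\sigma_A-u_x^3\|\lesssim\lambda^3/K$.

\smallskip\noindent\emph{Negligible terms.}
By Lemma \ref{free}, the part $s\in[\tau-n,\tau]$ of the integral in
\eqref{duh} contributes
$\lesssim\e n\lambda^2\bar p(\tau)^{1/2}\le CK\lambda^4$. For $s\le\tau-n$,
Proposition \ref{corr} gives $\|T_{\tau-s}\sigma_B\|\lesssim\lambda^{|B|}$. By
\eqref{kinds}, the monomials of degrees five and three contribute
\[
\lesssim\e\tau(\lambda^5+|\mf m|\lambda^3)
+\lambda^3\e\int_0^\tau\bar p(s)\,ds\lesssim\lambda^3/K .
\]

\noindent\emph{The terms of degree one.}
After the Fourier transform in $x$, these equal
\begin{equation}\label{lin}
\e\int_0^{\tau-n}\mb E\Big[\sum_{y\in A_s}w(A_s,y)e^{2\pi iz\cdot y/n}\Big]\,
T_{\tau-s}\hat\sigma(z)\,ds,
\end{equation}
where $A_0$ is now centred at $0$. We have
$|e^{2\pi iz\cdot y/n}-1|\le C\sqrt{\Lambda_z}\,|y|$. By Lemma \ref{stir}(i)
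and \eqref{heat},
\[
\mb E\Big[\chi(A_s)\sum_{y\in A_s}|y|\Big]\le C\bar p(s)\sqrt{1+s}.
\]
Removing the exponential from \eqref{lin} therefore costs
$\lesssim\lambda^3\sqrt{\tau\Lambda_z}\le\lambda^3\sqrt{\omega_z/K}$.

Next, integrate \eqref{mode} in time. Use $\|T_r\hat h\|\lesssim\lambda^2$ for
$r\le n$, and $\|T_r\hat h\|\lesssim\lambda^3$ for $r\ge n$. For $t\le\tau$,
\[
\|T_t\hat\sigma(z)-\hat\sigma(z)\|\lesssim
\tau\Lambda_z\lambda+\e\tau\lambda^3+\e n\lambda^2\le C\lambda\,\omega_z/K .
\]
The left-hand side is also $\lesssim\lambda$, and hence
$\lesssim\lambda\sqrt{\omega_z/K}$. By \eqref{par}, replacing
$T_{\tau-s}\hat\sigma(z)$ by $\hat\sigma(z)$ costs
$\lesssim\lambda^3\sqrt{\omega_z/K}$. What remains is
$\e\mf c\,\hat\sigma(z)$. Averaging over the $d$ directions proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{repl}]
Define $\vartheta_n$ by
\[
\lambda^{-2}(\mf m-2\gamma^2\e\mf c)=6v_n-2\vartheta_n .
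\]
By \eqref{H2}, $\mf m=-2\theta_n\lambda^2+2a_n\mf b_n/n^2$. Also
$a_n/n^2=\e(1+O(\e))$. Lemma \ref{counter} shows that
$\vartheta_n=\theta_n+o(1)$.

For $z\in\mc Z$ we have
$\widehat{u^3}(z)=8\lambda^3\widehat{(\ms PY)^3}(z)+O(n^{-10})$. By
\eqref{mode} and Lemma \ref{BG}, the function
$t_*\mc L\hat Y(z)+\gamma^2\lambda^{-3}(\hat h-T_\tau\hat h)(z)$ equals
\[
-t_*\Lambda_z\hat Y(z)-8\gamma^2\widehat{(\ms PY)^3}(z)
+(6v_n-2\vartheta_n)\hat Y(z),
\]
up to an error of norm $\lesssim\sqrt{\omega_z/K}$. On the other hand,
\[
-\nabla\mc H(Y)=-\ms AY-2\ms P\Pi(\ms PY)^3+(6v_n-2\vartheta_n)\ms P^2Y .
\]
We have $|8\gamma^2-2|\lesssim\lambda^2$ and
$1-e^{-2\tau\Lambda_z}\le C\sqrt{\omega_z/K}$. By \eqref{static} and
\eqref{PY}, the two expressions differ at frequency $z$ by a term of norm
$\lesssim\sqrt{\omega_z/K}$.
\end{proof}

\section{Proof of Lemmata \ref{fisher} and \ref{stab}}\label{sec:fisher}

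\begin{proof}[Proof of Lemma \ref{fisher}]
Let $g$ be the density of $\varrho\xi$, and write $w=y-X_0$, so that
$f(y)=\E[g(w)]$. Take expectations in the martingale identity for
$F=g(y-\cdot)$. Stationarity and Taylor's formula give
${\rm div}\,\mb J=0$, where
\[
\mb J(y)=\E\Big[-\ms b_0\,g(w)+\int\!\!\int_0^1(1-s)\,j\,
\big(j\cdot\nabla g(w-sj)\big)\,ds\,\ms k_0(dj)\Big].
\]
Let $\mb v=\frac12\nabla\log f+\nabla\mc H$. Then
$f\mb v-\mb J=\E[g(w)\mb R]$, with
\begin{align*}
\mb R={}&\ms b_0+\nabla\mc H(y)+\frac12({\rm Id}-\Gamma)\frac{\nabla g(w)}{g(w)}\\
&-\int\!\!\int_0^1(1-s)\,j\,
\frac{j\cdot\{\nabla g(w-sj)-\nabla g(w)\}}{g(w)}\,ds\,\ms k_0(dj).
\end{align*}
Since $X_0$ is bounded, $\mb v$ is a gradient of polynomial growth and $\mb J$
has Gaussian decay. Hence $\int\mb J\cdot\mb v=0$, and
$I(f|\mc H)=\E[\mb v(\widetilde X)\cdot\mb R]$, where $\mb R$ is now evaluated
at $y=\widetilde X$ and $w=\varrho\xi$. The Cauchy--Schwarz inequality gives
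$I(f|\mc H)\le\E|\mb R|^2$.

At $w=\varrho\xi$ we have $\nabla g/g=-\xi/\varrho$. Bounding the Hessian of
$g$ and using $J/\varrho\le D^{-1/2}$, the last term of $\mb R$ is at most
\[
C\varrho^{-2}J\,{\rm tr}\,\Gamma\,(1+|\xi|^2)\,e^{|\xi|/\sqrt D}
\]
in norm. It remains to note that
$\E[(1+|\xi|^2)^2e^{2|\xi|/\sqrt D}]\le CD^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stab}]
Let $(\ms f_z)_{z\in\Z^d}$ be the real orthonormal Fourier basis, with
$\ms f_0=1$. Let $(g_z)$ be independent standard Gaussian variables, with law
$\mathbb G$. In this proof, expectations and gradients refer to these
variables. Put
\[
\varphi_n=\sum_{z\in\mc Z}s_n(z)g_z\ms f_z,\qquad s_n(0)=1,\qquad
s_n(z)=(2t_*\Lambda_z)^{-1/2}\quad(z\ne0),
\]
and $s_n=0$ outside $\mc Z$. We have $s_n(z)\le C/(1+|z|)$. For $z\ne0$, both
$s_n(z)$ and $e^{-\tau\Lambda_z}s_n(z)$ converge to
$\sqrt{\kappa/8\pi^2|z|^2}$. If $d\ge3$, only $z=0$ is present. Thus
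$\varphi_n$ converges in $L^2(\mathbb G;H^{-s})$ to $\varphi=g_0+\psi$, where
$\psi$ has law $\mathbb Q_\kappa$ if $\kappa>0$, and $\psi=0$ if $\kappa=0$.

In these coordinates, the Gibbs measure $e^{-2\mc H}$ is proportional to
$e^{-W_n}\mathbb G$, where
\[
W_n=\int:\!(\ms P\varphi_n)^4\!:
+\,(6+2\vartheta_n)\int:\!(\ms P\varphi_n)^2\!:-\,\frac12(g_0^2-1).
\]
Here Wick powers refer to the full variance $1+v_n$. Let $\mc N$ be the
Gaussian number operator. Then $\mc NW_n$ is obtained by multiplying the
quartic term by $4$ and the quadratic terms by $2$.

\smallskip\noindent\emph{Nelson's estimate.}
We recall the argument, since our cut-off is not the usual one. Let $\Xi$ be
$W_n$ or $\mc NW_n$. For $R\ge2$, let $\Xi^R$ be the same expression built
from the frequencies $|z|\le R$. The truncated field has variance at most
$C\log R$, and the integral of its square is at least $g_0^2$. Hence
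$\Xi^R\ge-C\log^2R$. Wick's formula and Young's convolution inequality give
\[
\E[(\Xi-\Xi^R)^2]\le C\|s_n^2\mb 1_{|z|>R}\|_{\ell^{4/3}}
\big(1+\|s_n^2\|_{\ell^{4/3}}^3\big)\le CR^{-1/2}.
\]
By hypercontractivity,
$\mathbb G(\Xi<-C\log^2R-1)\le C\exp\{-R^{1/8}/C\}$. Therefore
\begin{equation}\label{nelson}
\sup_n\E[e^{-2\mc NW_n}]+\sup_n\E[e^{-2W_n}]<\infty .
\end{equation}
The same truncation shows that $W_n$ converges in $L^2$ to a variable $W$. The
law of $\varphi$ under $e^{-W}\mathbb G/\E[e^{-W}]$ is $\Phi_{\kappa,\theta}$.
By hypercontractivity again, $\E|\nabla W_n|^4\le C$.

\smallskip\noindent\emph{Uniform integrability.}
Let $F_n^2$ be the density of $f_n(\varphi)d\varphi$ with respect to
$\mathbb G$, in the coordinates $(g_z)_{z\in\mc Z}$. Since $s_n\le C$,
\[
\iota_n:=\E\big|\nabla F_n+\tfrac12F_n\nabla W_n\big|^2\le C\,I(f_n|\mc H)\to0 .
\]
Expand the square and integrate by parts:
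\[
\iota_n\ge\E|\nabla F_n|^2+\tfrac12\E[F_n^2\,\mc NW_n].
\]
Let $\mc S_n=\E[F_n^2\log F_n^2]$. Gross's inequality states that
$\E|\nabla F_n|^2\ge\mc S_n/2$. The entropy inequality and \eqref{nelson} give
$\frac12\E[F_n^2\mc NW_n]\ge-\mc S_n/4-C$. So $\mc S_n$ is bounded, and
$(F_n^2)$ is uniformly integrable.

\smallskip\noindent\emph{Identification of the limit.}
Fix $L,R\ge1$ and let $\Theta_n=\min\{F_ne^{W_n/2},L\}$. Let $\chi_R$ be the
$1$-Lipschitz function equal to $1$ on $[-R,R]$ and to $0$ outside
$[-R-1,R+1]$. The Gaussian Poincar\'e inequality gives
\[
{\rm Var}\big(\Theta_n\chi_R(W_n)\big)\le2e^{R+1}\iota_n
+2L^2\,\E\big[|\nabla W_n|^2\mb 1_{|W_n|\ge R}\big]
\le2e^{R+1}\iota_n+\frac{CL^2}R .
\]
Moreover, $\E[\Theta_n^2(1-\chi_R(W_n))^2]\le CL^2/R^2$. Letting $n\to\infty$
and then $R\to\infty$, we find that ${\rm Var}(\Theta_n)\to0$ for every $L$.

The variables $F_ne^{W_n/2}$ are tight. So every subsequence has a further
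subsequence along which they converge in probability to a constant $c$. Along
it, $F_n^2\to c^2e^{-W}$ in probability, and also in $L^1(\mathbb G)$ by
uniform integrability. This forces $c^2=1/\E[e^{-W}]$, so the whole sequence
converges. Since $\varphi_n\to\varphi$ in $H^{-s}$ in probability, the lemma
follows.
\end{proof}

\end{document}
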